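\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator*{\avg}{avg}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title{The maximum number of Hamilton paths in a tournament}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study Szele's problem of maximising the number of Hamilton paths in a tournament on $n$ vertices. We prove that the maximum is $(\kappa+o(1))\,n!/2^{n-1}$, where $\kappa=\cosh(1)/\cos(1)\approx 2.855958$. The same constant governs Hamilton cycles, as Wormald conjectured. For large odd $n$ we solve both problems exactly, by showing that the carousel is the unique extremal tournament.

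The proofs express the counts through permanents, and the permanents as Gaussian moments. They also give an asymptotic formula for the number of Hamilton paths and cycles in any regular tournament.
\end{abstract}
\maketitle

\section{Introduction}

A \emph{tournament} $T$ is an orientation of the complete graph on $[n]=\{1,\dots,n\}$. Let $\mathrm{hp}(T)$ and $\mathrm{hc}(T)$ be its numbers of directed Hamilton paths and cycles. Dividing by the means under a uniformly random orientation gives the \emph{normalised counts}
\[ Z_p(T):=\frac{2^{n-1}\,\mathrm{hp}(T)}{n!},\qquad Z_c(T):=\frac{2^{n}\,\mathrm{hc}(T)}{(n-1)!}. \]
In 1943, in one of the first uses of the probabilistic method, Szele \cite{Sz} observed that $\max_T Z_p(T)\ge1$ and asked how large the maximum is. The best lower bounds that we know of are constants, and the best upper bounds are slightly below $n^{5/4}$. Adler, Alon and Ross \cite{AAR} asked whether the maximum is bounded. Wormald \cite{Wo} conjectured that $\max_T Z_c(T)$ converges to a constant approximately equal to $2.855958$. Our first result settles both questions.

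\begin{theorem}[Asymptotics of the maximum]\label{t:max}
As $n\to\infty$, both $\max_T Z_p(T)$ and $\max_T Z_c(T)$ converge to
\[ \kappa:=\frac{\cosh 1}{\cos 1}=2.8559578\ldots \]
\end{theorem}

For odd $n$, the \emph{carousel} $R=R_n$ is the tournament on $\mathbb Z/n\mathbb Z$ in which $i$ beats $i+1,\dots,i+\frac{n-1}2$. Our second result identifies the maximiser.

\begin{theorem}[The extremal tournament of odd order]\label{t:exact}
Let $n$ be odd and sufficiently large. If a tournament $T$ on $n$ vertices is not isomorphic to $R_n$, then
\[ \mathrm{hp}(T)<\mathrm{hp}(R_n)\qquad\text{and}\qquad \mathrm{hc}(T)<\mathrm{hc}(R_n). \]
\end{theorem}

Both results rest on a formula valid for all tournaments. Let $S$ be the skew-symmetric matrix with $S_{ij}=1$ when $i$ beats $j$. Let $\one$ be the all-ones vector and $J=\one\one^T$, and put
\[ B:=S/n,\qquad X:=B^TB=-B^2,\qquad y:=B\one . \]
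Thus $ny_i$ is the out-degree of $i$ minus its in-degree, and $\sum_i y_i=0$. We write $|\cdot|$ for the Euclidean norm, and $\|\cdot\|$ and $\|\cdot\|_F$ for the operator and Frobenius norms. We have $\tr X=1-1/n$, and we shall see that $\|B\|\le 2/\pi+o(1)$. Define
\[ \Lambda(T):=\Big(\frac{\det(I+X)}{\det(I-X)}\Big)^{1/2},\qquad
\omega(T):=\exp\big(-y^TX(I-X)^{-1}y\big)\prod_{i}(1-y_i^2), \]
and note that $0\le\omega(T)\le e^{-|y|^2}$. Throughout, $n$ is large and error terms are uniform in $T$. The letters $c,C$ denote positive absolute constants, which may change from line to line.

\begin{theorem}[Asymptotics for a given tournament]\label{t:formula}
As $n\to\infty$,
\[ Z_p(T)=\Lambda(T)\,\omega(T)+o(1)\qquad\text{and}\qquad Z_c(T)=\Lambda(T)\,\omega(T)+o(1). \]
\end{theorem}

\begin{remark}
If $T$ is regular then $\omega(T)=1$, while $\log\Lambda(T)\ge\tr X$. So the normalised counts of every regular tournament lie between $e-o(1)$ and $\kappa+o(1)$. The lower value is attained whenever $\|X\|\to0$, for instance by Paley tournaments.
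\end{remark}

\subsection{Connections to the literature}

Szele conjectured that $\max Z_p=e^{o(n)}$. Alon \cite{Al} proved this, with the bound $O(n^{3/2})$, by applying Br\'egman's inequality for permanents. Friedgut and Kahn \cite{FK} lowered the exponent by $0.2507\ldots$, for both paths and cycles. In the other direction, Adler, Alon and Ross \cite{AAR} proved $\max Z_p\ge e-o(1)$. Wormald \cite{Wo} obtained a lower bound of about $2.8558$ for $\max Z_c$ by averaging over structured random tournaments. Cuckler \cite{Cu} showed that $Z_c(T)\ge e^{-o(n)}$ for every regular $T$.

The factor $\det(I-X)^{-1/2}$ is familiar from McCullagh's approximation to the permanent of a doubly stochastic matrix \cite{Mc}; see \cite{OS} for recent related work. Here we must also treat matrices with arbitrary row sums. Extremal spectral properties of the carousel were studied by Grzesik, Kr\'al', Lov\'asz and Volec \cite{GKLV} in connection with cycles of fixed length. Our Lemma \ref{l:sample} is a quantitative version of one of Coregliano's characterisations of the carousel \cite{Co}. The facts on switching in Section \ref{s:switch} are classical; see \cite{BC}.

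Our method comes from the work of Fyodorov and Muirhead \cite{FM} on spatial random permutations. They write a partition function as a permanent, convert it to a Gaussian moment by Reed's formula \cite{Re}, and estimate the moment by large deviations. The same representation underlies recent approximation algorithms \cite{AE}. Those works concern positive semidefinite matrices and the exponential order of the permanent. Our matrices are not symmetric, and we need to identify the constant factor.

\subsection{Overview of our analysis: Paths, permanents and Gaussian moments}

We first pass from paths and cycles to permanents, by known identities \cite{GJ,Wi}. We write $M[U]$ for a principal submatrix; empty determinants and permanents equal $1$.

\begin{lemma}\label{l:gj}
Let $M$ be an $n\times n$ matrix. Give each directed path or cycle on $[n]$ the product of the entries of $M$ along it as its weight. The total weights of the Hamilton paths and of the Hamilton cycles are, respectively,
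\[ \sum_{U\subseteq[n]}\det (J-M)[U]\,\per M[U^c]\qquad\text{and}\qquad -\frac1n\sum_{U\subseteq[n]}(-1)^{|U|}|U|\det M[U]\,\per M[U^c]. \]
\end{lemma}

\begin{proof}
For $V\subseteq[n]$, sorting the cycles of a permutation into two classes gives
\begin{equation}\label{e:gj}
\sum_{U\subseteq V}\det(-zM[U])\per M[V\setminus U]=\sum_{\pi\in \mathrm{Sym}(V)}\ \prod_{i\in V} M_{i\pi(i)}\prod_{\text{cycles }\gamma\text{ of }\pi}(1-z^{|\gamma|}).
\end{equation}
Differentiating at $z=1$ proves the second identity. Since $J$ has rank one, $\det(J-M)[U]$ equals $\det(-M[U])$ plus the sum, over non-empty directed paths $P$ in $U$, of the weight of $P$ times $\det(-M[U\setminus P])$. The first identity follows, because \eqref{e:gj} vanishes at $z=1$ unless $V$ is empty.
\end{proof}

We apply this to $M=J+S$, whose off-diagonal entries are $2$ on arcs and $0$ elsewhere. Next we pass to Gaussian moments. A standard complex Gaussian variable has density $\pi^{-1}e^{-|z|^2}$. A \emph{Gaussian vector} will always mean a complex linear image of independent such variables.

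\begin{lemma}[Reed's formula \cite{Re}]\label{l:reed}
If $(V_1,\dots,V_n,W_1,\dots,W_n)$ is a Gaussian vector, then $\E\prod_iV_i\overline{W_i}=\per\big(\E V_i\overline{W_j}\big)_{i,j}$.
\end{lemma}

In our application one Gaussian coordinate represents $J$ and is of size $\sqrt n$. The others fluctuate around it and produce a determinant. The main work is to show that their large deviations are negligible. The outcome is the following.

\begin{theorem}[Asymptotics for the permanent]\label{t:per}
Put $\Phi(T):=\omega(T)\det(I-X)^{-1/2}$. Then
\begin{equation}\label{e:per1}
\per(J+S)=n!\,\big(\Phi(T)+o(1)\big).
\end{equation}
Moreover, for all complex $t$ with $|t|\le21/20$,
\begin{equation}\label{e:per2}
|\per(J+tS)|\le Ce^{C|y|^2}n!.
\end{equation}
\end{theorem}

The first statement leads to Theorem \ref{t:formula}. The second allows us to truncate an expansion in powers of $S$ at logarithmic order. The truncated expansion is accurate enough to detect the reversal of a single arc of the carousel.

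\subsection{The variational problem}

By Theorem \ref{t:formula}, the asymptotic problem is to maximise
\begin{equation}\label{e:loglambda}
\log\Lambda(T)=\sum_{l\text{ odd}}\frac{\tr X^l}{l}.
\end{equation}
The carousel maximises each term. A \emph{diamond} is a set of four vertices consisting of a cyclic triangle and a vertex that beats all three others or loses to all three. Let $D(T)$ be the number of diamonds divided by $n^4$. For odd $n$ put $\Gamma(T):=\log\Lambda(R)-\log\Lambda(T)$. A subscript $R$ indicates an object computed for the carousel.

\begin{proposition}\label{p:var}
For odd $n$, every vertex $x$ and every $l\ge1$,
\begin{equation}\label{e:diag}
(X^l)_{xx}\le n^{-1}\tr X_R^l,
\end{equation}
and
\begin{equation}\label{e:gap}
\Gamma(T)\ge c\,n^{-2/3}D(T).
\end{equation}
Also $\Lambda(R_n)\to\kappa$. For $n$ of either parity, $\|B\|\le2/\pi+o(1)$ and $\Lambda(T)\le\kappa+o(1)$.
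\end{proposition}

\subsection{Open questions and discussion}

\begin{enumerate}
\item Which tournaments are extremal for even $n$? In that case we determine the maximum only asymptotically. No tournament of even order is regular, and the placement of the degree imbalances must be taken into account.
\item From which $n$ onwards does Theorem \ref{t:exact} hold? Our argument does not give an explicit threshold.
\end{enumerate}

\subsection{Overview of the remainder of the paper}

Section \ref{s:var} proves Proposition \ref{p:var}, and Section \ref{s:gauss} proves Theorem \ref{t:per}. Section \ref{s:local} compares the carousel with its close competitors. Section \ref{s:final} deduces Theorems \ref{t:max}--\ref{t:formula}.

\section{The variational problem: Switching and rearrangement}\label{s:var}

In this section we prove Proposition \ref{p:var}. The main tool is a rearrangement inequality which is sharp for transitive tournaments.

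\subsection{Switching and diamonds}\label{s:switch}

\emph{Switching} at a vertex reverses all arcs at that vertex. It conjugates $S$ by a diagonal sign matrix, so it preserves each $(X^l)_{xx}$. A set of four vertices has Pfaffian $\pm3$ if it is a diamond and $\pm1$ otherwise, so switching also preserves diamonds.

By switching we can make a given vertex $x$ beat all the others. The diamonds containing $x$ then correspond to the cyclic triangles of $T-x$. Hence a tournament is diamond-free exactly when it can be switched to a transitive one.

\begin{lemma}\label{l:diamond}
For odd $n$, the only regular diamond-free tournament is $R_n$, up to isomorphism. If $n\ge12$, every diamond of $T$ has a vertex that lies in at least $n/2$ diamonds.
\end{lemma}

\begin{proof}
The carousel is regular. It is diamond-free because its in- and out-neighbourhoods are transitive. Conversely, a diamond-free tournament can be labelled so that $S_{ij}=e_ie_j\sgn(j-i)$ with $e_i=\pm1$. Regularity means that $\sum_{j>i}e_j=\sum_{j<i}e_j$ for all $i$. This forces $e_{i+1}=-e_i$, which proves uniqueness.

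Let $\{x,a,b,c\}$ be a diamond, and switch so that $x$ beats all other vertices. Let $z$ be a fifth vertex. Either $\{z,a,b,c\}$ is a diamond, or $z$ forms a cyclic triangle with two of $a,b,c$. In both cases $z$ forms a diamond with three vertices of the original one. So one of those four vertices lies in at least $3(n-4)/4\ge n/2$ diamonds.
\end{proof}

\subsection{A rearrangement inequality}

For $f\in\mathbb R^{2m}$, let $f^*$ be the non-increasing rearrangement of $(|f_i|)$. Define $f^\sharp\in\mathbb R^m$ by $f^\sharp_j=(f^*_{2j-1}+f^*_{2j})/2$. For $g,g'\in\mathbb R^m$, write $g\preceq g'$ if $\sum_{i\le j}g_i\le\sum_{i\le j}g'_i$ for every $j$. By summation by parts, this implies $\langle g,u\rangle\le\langle g',u\rangle$ for non-negative non-increasing $u$.

Define a symmetric $m\times m$ matrix $H$ by
\[ (Hg)_i=2\sum_{j\le m-i}g_j+g_{m+1-i}. \]
It maps non-negative vectors to non-negative non-increasing ones, and so it preserves $\preceq$.

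\begin{lemma}\label{l:rearr}
If $A$ is a skew-symmetric $2m\times2m$ matrix with entries in $[-1,1]$, then $(Af)^\sharp\preceq Hf^\sharp$ for all $f$. If $A_{ij}=\sgn(j-i)$, then $|A^r\one|^2=2\langle\one,H^{2r}\one\rangle$ for all $r\ge0$.
\end{lemma}

\begin{proof}
Let $e,e'\in\{0,\pm1\}^{2m}$ have supports of sizes $a$ and $b$. The supports meet in at least $(a+b-2m)_+$ points. Split the intersection into the part where $e=e'$ and the part where $e=-e'$. By skew-symmetry, the pairs of indices inside either part contribute zero in total to $e^TAe'$. Hence
\[ e^TAe'\le\varphi(a,b):=ab-\big\lceil\tfrac12(a+b-2m)_+^2\big\rceil. \]
Direct computation gives
\[ \varphi(2i,2j)=2\langle\one_{[j]},H\one_{[i]}\rangle,\qquad 2\varphi(2i,2j-1)=\varphi(2i,2j)+\varphi(2i,2j-2). \]
Write $f=\sum_b(f_b^*-f^*_{b+1})e^{(b)}$, where $f^*_{2m+1}=0$ and $e^{(b)}\in\{0,\pm1\}^{2m}$ has support of size $b$. For $a=2i$ we obtain
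\[ e^TAf\le\sum_bf_b^*\big(\varphi(2i,b)-\varphi(2i,b-1)\big)=2\langle Hf^\sharp,\one_{[i]}\rangle. \]
Maximising over $e$ proves the first claim.

Now let $A_{ij}=\sgn(j-i)$. Then $A$ maps $(g_m,\dots,g_1,g_1,\dots,g_m)$ to $(g'_1,\dots,g'_m,-g'_m,\dots,-g'_1)$, where $g'=Hg$. It maps the latter vector to $-(g''_m,\dots,g''_1,g''_1,\dots,g''_m)$, where $g''=Hg'$. Since $|A^r\one|^2=\one^T(-A^2)^r\one$, the second claim follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:var}]
Let $n=2m+1$. Fix a vertex $x$ and switch so that it beats all the others. Let $A$ be the matrix of $T-x$, and put $u_r=|A^r\one|^2$. Taking a Schur complement in $(I-zS)^{-1}$ and setting $w=-z^2$ gives
\begin{equation}\label{e:schur}
\sum_{l\ge0}w^l\big((S^TS)^l\big)_{xx}=\Big(1-\sum_{r\ge0}u_rw^{r+1}\Big)^{-1}.
\end{equation}
By Lemma \ref{l:rearr},
\[ u_r\le\|A^{2r}\one\|_{\ell^1}\le u_r^*:=2\langle\one,H^{2r}\one\rangle. \]
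Equality holds for the carousel, since $T-x$ is then transitive. The coefficients in \eqref{e:schur} are increasing in the $u_r$, so \eqref{e:diag} follows. We also see that the deficit in $((S^TS)^3)_{xx}$ is at least $u_2^*-u_2$.

Let $\tau_x$ be the number of diamonds containing $x$. We next show that
\begin{equation}\label{e:deficit}
u_2^*-u_2\ge cn\,\tau_x^{4/3}.
\end{equation}
Put $v=A\one$ and $d_j=\sum_{i\le j}(H\one-v^\sharp)_i$. The $d_j$ are integers with $0\le d_j\le2mj$. So $W:=\sum_j jd_j$ is an integer in $[0,2m^4]$.

We have $(H\one)_i=2(m-i)+1$. The formula for the number of cyclic triangles in terms of the degrees reads $8\tau_x=2|H\one|^2-|v|^2$. Since $|v|^2\ge2|v^\sharp|^2$, summation by parts gives
\begin{equation}\label{e:tau}
8\tau_x\le4\langle H\one,H\one-v^\sharp\rangle\le8\sum_jd_j.
\end{equation}
On the other hand $u_2\le\|A^3v\|_{\ell^1}\le2\langle H^3\one,v^\sharp\rangle$. With the convention $(H^3\one)_{m+1}=0$,
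\[ (H^3\one)_j-(H^3\one)_{j+1}\ge(H^2\one)_{m+1-j}\ge\sum_{i\le j}(H\one)_i\ge jm. \]
Summation by parts now gives $u_2^*-u_2\ge2mW$.

It remains to compare $W$ with $\sum_j d_j$. Since $v^\sharp_j\le2m$, the sequence $d_j+j^2$ is non-decreasing. Let $1\le a\le m/2$ be an integer. Some $i\in(a,2a]$ has $d_i\le W/a^2$, so $d_j\le W/a^2+4a^2$ for all $j\le a$. Therefore $\sum_jd_j\le2W/a+4a^3$. If $W\ge1$, the choice $a=\lceil W^{1/4}/4\rceil$ gives $\sum_jd_j\le16W^{3/4}$. This bound also holds if $W=0$. Together with \eqref{e:tau}, it proves \eqref{e:deficit}.

By \eqref{e:loglambda}, \eqref{e:diag} and \eqref{e:deficit},
\[ \Gamma(T)\ge\tfrac13(\tr X_R^3-\tr X^3)\ge cn^{-5}\sum_x\tau_x^{4/3}. \]
By Lemma \ref{l:diamond}, the sum of $\tau_x$ over the vertices with $\tau_x\ge n/2$ is at least $n^4D(T)$. This proves \eqref{e:gap}.

The principal minors of a transitive tournament matrix are $1$ in even order and $0$ in odd order. Hence
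\[ \det(I+zS_R)=\tfrac12\big((1+z)^n+(1-z)^n\big). \]
Its zeros show that $\|S_R\|=\cot(\pi/2n)\le2n/\pi$. Taking $z=1/n$ and $z=\mathrm i/n$ gives $\det(I+X_R)^{1/2}\to\cosh1$ and $\det(I-X_R)^{1/2}\to\cos1$. Letting $l\to\infty$ in \eqref{e:diag} gives $\|S\|\le\|S_R\|$.

If $n$ is even, add a vertex. This does not decrease $\|S\|$, and it changes $B$ (padded with zeros) by $o(1)$ in Frobenius norm. So it changes $X$ by $o(1)$ in trace norm, and $\Lambda$ by $o(1)$.
\end{proof}

\section{The permanent: Gaussian moments and large deviations}\label{s:gauss}

In this section we prove Theorem \ref{t:per}. We write $a\cdot b=\sum_ia_ib_i$, without conjugation, and set
\[ \lambda:=11/10,\qquad w_k:=n^k(n-k)!/n!\quad(0\le k\le n). \]
Note that $1\le w_k\le e^{k^2/n}$ for $k\le n/2$. The central estimate is the following.

\begin{proposition}\label{p:moment}
Let $\xi$ be a Gaussian vector in $\mathbb C^n$ with $\sum_i\xi_i=0$. Suppose that its covariance $K$ satisfies $\|K\|\le0.68$ and $(K^2)_{ii}\le25/n$ for all $i$. Let $y\in\mathbb C^n$ be any vector with $\sum_iy_i=0$, and let $P_k$ be the part of $\prod_i(1+y_i+\xi_i)$ of degree $k$ in $\xi$. Then
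\[ w_k\,\E|P_k|^2\le C\lambda^{-k/2}e^{C|y|^2}\qquad(0\le k\le n). \]
If $y\in[-1,1]^n$ and $|y|^2\le\sqrt n$, then $e^{C|y|^2}$ may be replaced by $e^{-c|y|^2}$.
\end{proposition}

\subsection{The moment bound}

The trace of $K$ can be of order $\sqrt n$, and a pointwise bound on the product would lose a factor $e^{C\sqrt n}$. We therefore integrate out the small eigenvalues first. Put
\[ \psi(z):=2\log\max\{|1+z|,1/4\}-2\re z. \]

\begin{lemma}\label{l:small}
For each $\varepsilon>0$ there are $\tau,C_\varepsilon>0$ with the following property. Let $\xi$ be a Gaussian vector with $\sum_i\xi_i=0$, whose covariance satisfies $\|K\|\le\tau$ and $\|K\|_F^2\le31$. Then for every $z\in\mathbb C^n$ with $\sum_iz_i=0$,
\[ \E\prod_i|1+z_i+\xi_i|^2\le C_\varepsilon\exp\Big(\sum_i\psi(z_i)+\varepsilon|z|^2\Big). \]
\end{lemma}

\begin{proof}
For each $a\in\mathbb C$ there are random variables $\zeta,\chi$ with $|\zeta|=12$, $|\chi|\le1$ and $|\E\zeta-1|\le6|a-1|$, such that
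\[ a+u=\max\{|a|,1/4\}\;\E[\chi e^{\zeta u}]\qquad\text{for all }u\in\mathbb C. \]
If $|a|\ge1/6$, give $\zeta$ the density $1+2\re(\bar\zeta/(144a))$ with respect to the uniform law on the circle. Then $\E e^{\zeta u}=1+u/a$, and $\chi$ can be constant. If $|a|<1/6$, take $\zeta$ uniform and $\chi=4(a+\bar\zeta/144)$.

Apply this independently to each $a=1+z_i$, and put $\eta_i=\zeta_i-1$. Then $\mu:=\E\eta$ satisfies $|\mu|\le6|z|$, and $\zeta\cdot\xi=\eta\cdot\xi$. Let $\eta'$ be an independent copy of $\eta$. Integrating over $\xi$ gives
\[ \E\prod_i|1+z_i+\xi_i|^2\le e^{\sum_i\psi(z_i)}\,\E\exp\re\big(\eta\cdot K\overline{\eta'}\big). \]
By Hoeffding's lemma, $\E\exp\re((\eta-\mu)\cdot v)\le e^{72|v|^2}$ for every $v\in\mathbb C^n$. Also $|\mu||v|\le\varepsilon|z|^2/2+18|v|^2/\varepsilon$. Put $b=72+18/\varepsilon$. The last expectation is then at most
\[ e^{\varepsilon|z|^2/2}\,\E e^{b|K\bar\eta|^2}\le e^{(\varepsilon/2+72b\tau^2)|z|^2}\,\E e^{2b|K(\bar\eta-\bar\mu)|^2}. \]
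For a standard Gaussian vector $g$ we have $e^{2b|v|^2}=\E\exp(\sqrt{8b}\,\re(g\cdot v))$. A second use of Hoeffding's lemma therefore gives
\[ \E e^{2b|K(\bar\eta-\bar\mu)|^2}\le\E e^{576b|K^Tg|^2}=\det(I-576bK^2)^{-1}\le e^{1152b\|K\|_F^2}, \]
provided that $576b\tau^2\le1/2$. Choose $\tau$ so that this holds and $72b\tau^2\le\varepsilon/2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:moment}]
Put $\tilde\xi=\sqrt\lambda\,\xi$. Its covariance $\tilde K$ has $\|\tilde K\|\le3/4$ and $(\tilde K^2)_{ii}\le31/n$. Homogeneous polynomials in $\xi$ of different degrees are orthogonal, so
\begin{equation}\label{e:sum1}
\sum_k\lambda^k\,\E|P_k|^2=\E\prod_i|1+y_i+\tilde\xi_i|^2.
\end{equation}

We use two bounds on $\psi$. First, $\psi(z)\le|z|^2$ everywhere, because $2\log\max\{|a|,1/4\}\le|a|^2-1$. Second, there are $c_0\in(0,1]$ and $\delta>0$ such that
\begin{equation}\label{e:psi}
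\psi(u+\mathrm iv)\le-c_0u^2+\tfrac54v^2\qquad\text{whenever }\operatorname{dist}(u+\mathrm iv,[-1,1])\le\delta.
\end{equation}
Indeed $\psi(u+\mathrm iv)=-u^2+v^2+O(|u|^3+|v|^3)$ near the origin, while $\psi$ is continuous and is negative on $[-1,1]\setminus\{0\}$.

Take $\varepsilon=\min\{c_0/8,1/50\}$, and $\tau$ as in Lemma \ref{l:small}. Split $\tilde\xi=\xi^{(1)}+\xi^{(2)}$ into independent parts, where $\xi^{(1)}$ is the projection onto the eigenspaces of $\tilde K$ with eigenvalue above $\tau$. Both parts have coordinate sum zero. The first lies in a space of dimension at most $31/\tau^2$. Writing $\rho=|\xi^{(1)}|$, we therefore have $\E e^{1.29\rho^2}\le C$, as $1.29\cdot\frac34<1$. Moreover $\xi^{(1)}=\tilde Kv$ with $|v|\le\rho/\tau$, so that
\[ \max_i|\xi^{(1)}_i|\le\sqrt{31/n}\;\rho/\tau. \]

Apply Lemma \ref{l:small} to $\xi^{(2)}$, with $z=y+\xi^{(1)}$. Since $\sum_i\psi(z_i)\le|z|^2\le\frac54\rho^2+5|y|^2$, the sum \eqref{e:sum1} is at most $Ce^{6|y|^2}$. If $y\in[-1,1]^n$ and $|y|^2\le\sqrt n$, we have the better bound
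\[ \sum_i\psi(z_i)\le\tfrac54\rho^2-\tfrac12c_0|y|^2. \]
For $\rho\le\delta\tau\sqrt{n/31}$ this follows from \eqref{e:psi}. For larger $\rho$ it follows from $\psi(z_i)\le|z_i|^2$, since then $|y|=o(\rho)$. In this case, as $\varepsilon|z|^2\le2\varepsilon(\rho^2+|y|^2)$, the sum \eqref{e:sum1} is at most $Ce^{-c_0|y|^2/4}$. Since $w_k\le\lambda^{k/2}$ for $k\le n^{3/4}$, the proposition holds in that range.

For larger $k$ a cruder estimate suffices. Let $g_0$ be an independent standard complex Gaussian variable. By the inequality of arithmetic and geometric means, and because $y$ and $\tilde\xi$ are orthogonal to $\one$,
\[ n!\sum_k\lambda^kw_k\E|P_k|^2=\E\prod_i\big|(1+y_i)g_0+\sqrt n\,\tilde\xi_i\big|^2\le\E\Big(a_0|g_0|^2+\tfrac54|\tilde\xi|^2\Big)^n, \]
where $a_0=1+5|y|^2/n$. Let $a_1,\dots,a_n\le15/16$ be the eigenvalues of $\frac54\tilde K$. The last expectation is $n!$ times the complete homogeneous symmetric polynomial of degree $n$ in $a_0,\dots,a_n$. It is therefore at most
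\[ n!\,a_0^n\prod_{j\ge1}(1-a_j)^{-1}\le n!\,e^{5|y|^2+C\sqrt n}, \]
since $\tr\tilde K\le\sqrt{31n}$. This proves both claims for $k>n^{3/4}$.
\end{proof}

\subsection{Evaluation of the permanent}

\begin{proof}[Proof of Theorem \ref{t:per}]
Let $|t|\le21/20$ and $\Pi=I-J/n$. Since $\Pi S\Pi=S-y\one^T+\one y^T$,
\[ J+tS=(\one+ty)(\one-ty)^T+nQ,\qquad Q:=(t^2yy^T+t\,\Pi S\Pi)/n. \]
The row and column sums of $Q$ vanish, and $|Q_{ij}|\le5/n$. If $|y|^2\le n/200$, then Proposition \ref{p:var} gives $\|Q\|\le0.68$.

Take a singular value decomposition $Q=U\Sigma V^*$ and a standard Gaussian vector $g$. Put $\xi=U\Sigma^{1/2}g$ and $\xi'=V\Sigma^{1/2}g$. Their covariances are $(QQ^*)^{1/2}$ and $(Q^*Q)^{1/2}$, so Proposition \ref{p:moment} applies to both when $|y|^2\le n/200$. Let $P_k$ and $P'_k$ be the parts of degree $k$ of
\[ P=\prod_i(1+ty_i+\xi_i)\qquad\text{and}\qquad P'=\prod_i(1-\bar ty_i+\xi'_i). \]
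Apply Lemma \ref{l:reed} to the variables $(1+ty_i)g_0+\sqrt n\,\xi_i$ and $(1-\bar ty_i)g_0+\sqrt n\,\xi_i'$, and integrate over $g_0$. This gives
\begin{equation}\label{e:chaos}
\frac{\per(J+tS)}{n!}=\sum_{k=0}^nw_k\,\E\big[P_k\overline{P'_k}\big].
\end{equation}
The Cauchy--Schwarz inequality now proves \eqref{e:per2} for $|y|^2\le n/200$. For larger $|y|$ the trivial bound $3^nn!$ suffices.

We turn to \eqref{e:per1}, taking $t=1$ and $U,V$ real. By passing to subsequences, we may assume that one of three cases holds.

\smallskip\noindent\textbf{Case 1: $|y|^2>\sqrt n$.}
Br\'egman's inequality \cite{Br} states that a $0$--$1$ matrix with positive row sums $d_i$ has permanent at most $\prod_i(d_i!)^{1/d_i}$. Entrywise, $J+S$ is at most twice such a matrix, with $2d_i=n+1+ny_i$. From $d!\le e\sqrt d\,(d/e)^d$ we get $(d!)^{1/d}\le(d+2+\log d)/e$. With $\nu=(5+2\log n)/n$, it follows that
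\[ \per(J+S)\le(n/e)^n\prod_i(1+\nu+y_i)\le n!\,e^5n^2e^{-|y|^2/5}. \]
Here we used $\sum_iy_i=0$ and $\log(1+x)\le x-x^2/4$ on $(-1,1]$. Both $\per(J+S)/n!$ and $\Phi(T)$ therefore tend to zero.

\smallskip\noindent\textbf{Case 2: $|y|^2\le\sqrt n$ and $|y|\to\infty$.}
Again both tend to zero, by \eqref{e:chaos} and the last claim of Proposition \ref{p:moment}.

\smallskip\noindent\textbf{Case 3: $|y|$ is bounded.}
Implied constants may now depend on the bound. Put
\[ F=e^{-y\cdot\xi-\xi\cdot\xi/2}\prod_i(1+y_i),\qquad F'=e^{y\cdot\xi'-\xi'\cdot\xi'/2}\prod_i(1-y_i), \]
with homogeneous parts $F_k$ and $F_k'$. We claim that $P_k-F_k\to0$ in $L^2$ for each fixed $k$.

The set $A=\{i:|y_i|>1/2\}$ has bounded size. As a formal series in $\xi$,
\[ P=\prod_{i\in A}(1+y_i+\xi_i)\prod_{i\notin A}(1+y_i)\,\exp\Big(\sum_{l\ge1}\frac{(-1)^{l-1}}lp_l\Big),\qquad p_l=\sum_{i\notin A}\Big(\frac{\xi_i}{1+y_i}\Big)^l. \]
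So $P_k$ is a polynomial with bounded coefficients in $p_1,\dots,p_k$ and $(\xi_i)_{i\in A}$. On Gaussian polynomials of bounded degree, all $L^q$ norms with $q<\infty$ are equivalent \cite[Theorem 5.10]{Ja}. The variables $y\cdot\xi$ and $\xi\cdot\xi$ are bounded in $L^2$. It thus suffices to show that
\[ \xi_i,\qquad p_1+y\cdot\xi,\qquad p_2-\xi\cdot\xi,\qquad p_l\ \ (l\ge3) \]
tend to zero in $L^2$.

The covariance $K$ of $\xi$ has $\sum_jK_{ij}^2\le25/n$, and in particular $|K_{ij}|\le5/\sqrt n$. This deals with $\xi_i$. For real $b_i$,
\[ \E\Big|\sum_ib_i\xi_i^l\Big|^2=l!\sum_{i,j}b_ib_jK_{ij}^l. \]
Using $\sum_i\xi_i=0$, we can write $p_1+y\cdot\xi=\sum_ib_i\xi_i$ with $|b_i|\le Cy_i^2$, so its second moment is $O(n^{-1/2})$. Next, $p_2-\xi\cdot\xi=\sum_ib_i\xi_i^2$ with $|b_i|\le C|y_i|$, so its second moment is $O(1/n)$. For $l\ge3$ we have $\E|p_l|^2=O(n^{1-l/2})$. This proves the claim. The same argument applies to $P'_k-F'_k$.

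For real $b,b'$ and $0\le\sigma<1$, a Gaussian integration (Mehler's formula) gives
\[ \E\Big[e^{bg_0-\sigma g_0^2/2}\,\overline{e^{b'g_0-\sigma g_0^2/2}}\Big]=\frac1{\sqrt{1-\sigma^2}}\exp\frac{2bb'-\sigma(b^2+b'^2)}{2(1-\sigma^2)}. \]
Since $\xi\cdot\xi=\xi'\cdot\xi'=g\cdot\Sigma g$, we may apply this to each coordinate of $g$. It shows that $\sum_k\lambda^k\E|F_k|^2$ is bounded, and likewise for $F'$. Proposition \ref{p:moment} and dominated convergence then show that \eqref{e:chaos} equals $\E[F\overline{F'}]+o(1)$. The same formula gives
\[ \E[F\overline{F'}]=\det(I-Q^TQ)^{-1/2}\,e^{-y^TNy}\prod_i(1-y_i^2), \]
where
\[ N=Q(I-Q^TQ)^{-1}+\tfrac12QQ^T(I-QQ^T)^{-1}+\tfrac12Q^TQ(I-Q^TQ)^{-1}. \]
Since $\|Q-B\|_F\to0$, we may replace $Q$ by $B$ at the cost of $o(1)$. The first term of $N$ then becomes skew-symmetric, and the other two sum to $X(I-X)^{-1}$. This proves \eqref{e:per1}.
\end{proof}

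\section{Tournaments close to the carousel: Cluster expansion}\label{s:local}

In this section $n$ is odd, and $Z$ denotes either $Z_p$ or $Z_c$. Put
\[ \Theta:=\Gamma(T)+|y|^2,\qquad\delta:=D(T)+|y|^2. \]
Each $ny_i$ is an integer. So Lemma \ref{l:diamond} and \eqref{e:gap} give, for $T\not\cong R$,
\begin{equation}\label{e:theta}
\Theta\ge cn^{-5}\qquad\text{and}\qquad\delta/n\le Cn^{-1/3}\Theta.
\end{equation}
Our aim is an estimate whose error is small compared with $\Theta$, however small $\Theta$ may be.

\begin{proposition}\label{p:local}
Along any sequence of tournaments $T\not\cong R$ with $n\to\infty$ and $\Theta\to0$,
\[ Z(T)-Z(R)=-Z(R)\big(\Gamma(T)+y^T(I-X)^{-1}y\big)+o(\Theta). \]
\end{proposition}

\subsection{Small subtournaments}

For a directed multigraph $G$, let $s(G,T)$ be the average of $\prod_{uv\in E(G)}S_{\phi(u)\phi(v)}$ over all maps $\phi:V(G)\to[n]$.

\begin{lemma}\label{l:sample}
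If $G$ has at most $k$ vertices and $k^3\le n/8$, then $|s(G,T)-s(G,R)|\le Ck^6\delta$.
\end{lemma}

\begin{proof}
Assume $k\ge2$, and write $D=D(T)$. A uniformly random sequence of $k$ distinct vertices induces a tournament on $[k]$. Let $\mu$ be its law for $T$ minus its law for $R$. By conditioning on which values of $\phi$ coincide, it suffices to prove $\|\mu\|_{\ell^1}\le Ck^6\delta$. The tournaments containing a diamond have total $|\mu|$-mass at most $k^4D$.

Write a tournament on $[k]$ as $(F,e)$. Here $F$ is its restriction to $[k-1]$, and $e_i=\pm1$ is the $(i,k)$ entry of its matrix. Given the first $k-1$ sampled vertices $x_1,\dots,x_{k-1}$, the mean of $e_i$ is $(ny_{x_i}-\sum_jF_{ij})/(n-k+1)$. By integrality, $\frac1n\sum_x|y_x|\le|y|^2$. Let $M_i(F)$ be the sum of $\mu(F,e)e_i$ over those $e$ for which $(F,e)$ is diamond-free. It follows that
\begin{equation}\label{e:balance}
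\sum_F|M_i(F)|\le2|y|^2+\frac{2k}n\|\mu\|_{\ell^1}+k^4D.
\end{equation}

Suppose that $F$ is transitive in the natural order. By the Pfaffian criterion, $(F,e)$ is diamond-free exactly when $e$ has at most one sign change. That is, $e=\pm e^{(j)}$ for some $1\le j\le k-1$, where $e^{(j)}$ is $1$ on $[j]$ and $-1$ elsewhere. Put $m_j=\mu(F,e^{(j)})-\mu(F,-e^{(j)})$. Then
\[ 2m_j=M_j(F)-M_{j+1}(F)\quad(j<k-1),\qquad2m_{k-1}=M_{k-1}(F)+M_1(F). \]
Hence $\sum_j|m_j|\le\sum_i|M_i(F)|$. The same holds for every diamond-free $F$, after a signed permutation of the coordinates of $e$.

By \eqref{e:balance}, switching at vertex $k$ therefore changes $\mu$ by at most $Ck^5\delta+4k^2\|\mu\|_{\ell^1}/n$ in $\ell^1$. Since $\mu$ is invariant under relabelling, this holds at every vertex. So the average $\bar\mu$ of $\mu$ over all switchings satisfies
\[ \|\mu-\bar\mu\|_{\ell^1}\le Ck^6\delta+\tfrac12\|\mu\|_{\ell^1}. \]
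Switchings and relabellings together act transitively on the diamond-free tournaments, so $\bar\mu$ is constant on them. Its total mass is zero, whence $\|\bar\mu\|_{\ell^1}\le2k^4D$. The lemma follows.
\end{proof}

\subsection{The expansion}

Let $\beta_k$ be the sum of $\prod_{ij\in F}B_{ij}$ over all sets $F$ of $k$ ordered pairs that form vertex-disjoint directed paths. Thus $\beta_0=1$, and $\beta_k=0$ for $k\ge n$. Put $b_T(t)=\sum_k\beta_kt^k$.

\begin{lemma}\label{l:series}
We have $Z(T)=\sum_{k<n}\tilde w_k\beta_k$, where $\tilde w_k=w_k$ for $Z_p$ and $\tilde w_k=w_kn/(n-k)$ for $Z_c$. If $|y|\le1$, then $\tilde w_k|\beta_k|\le C(k+1)(20/21)^k$.
\end{lemma}

\begin{proof}
A set $F$ as above occurs in $(n-k)!$ linear orders of $[n]$, and in $(n-k-1)!$ cyclic orders. Hence
\[ f(t):=\frac1{n!}\sum_{\pi\in\mathrm{Sym}(n)}\prod_{i<n}\big(1+tS_{\pi(i)\pi(i+1)}\big)=\sum_kw_k\beta_kt^k, \]
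and $f(1)=Z_p(T)$. The corresponding expansion over cyclic orders gives $Z_c(T)$. Its term of degree $n$ vanishes by reversal, since $n$ is odd.

By Lemma \ref{l:gj}, with $\avg$ denoting the average,
\begin{equation}\label{e:f}
f(t)=\sum_{j=0}^n\frac{(-t)^j}{j!}\avg_{|U|=j}\Big(\det S[U]\,\frac{\per(J+tS)[U^c]}{(n-j)!}\Big).
\end{equation}
Let $|y|\le1$ and $|t|\le21/20$. If $j\le n/2$, the vector $y'$ of $T-U$ has $|y'|\le2+2j/\sqrt n$. So by \eqref{e:per2} the last fraction is at most $C^{j+1}$ in modulus. For $j>n/2$ this bound is trivial. Hadamard's inequality gives $|\det S[U]|\le j^{j/2}$, and hence $|f(t)|\le C$. Cauchy's estimate and the inequality $n/(n-k)\le k+1$ finish the proof.
\end{proof}

We next expand $\log b_T$ over connected graphs. The number $k!\beta_k$ is a sum over sequences of pairs $(i_a,j_a)_{a\in[k]}$ with distinct tails $i_a$, distinct heads $j_a$, and no directed cycle. The indicator that the tails are distinct is
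\[ \sum_{\pi\in\mathrm{Sym}(k)}\sgn(\pi)\,\mathbf 1\{i_a=i_{\pi(a)}\text{ for all }a\}. \]
The heads are treated in the same way, with a permutation $\sigma$. We remove cycles by inclusion--exclusion. A collection of cycles is encoded by a permutation $\gamma$ of a subset of $[k]$, with $j_a=i_{\gamma(a)}$ on that subset. It carries the sign $(-1)^{\mathrm{cyc}(\gamma)}$.

A triple $(\pi,\sigma,\gamma)$ glues $k$ labelled arcs into a directed multigraph $G$. We call the arcs in the domain of $\gamma$ \emph{marked}; they lie on directed cycles of $G$. Signs and weights are multiplicative over components. So the exponential formula gives, as formal power series,
\begin{equation}\label{e:cluster}
\log b_T(t)=\sum_{k\ge1}\frac{t^k}{k!}\sum_{(\pi,\sigma,\gamma):\ G\text{ connected}}\sgn(\pi)\sgn(\sigma)(-1)^{\mathrm{cyc}(\gamma)}\,n^{1-g}s(G,T),
\end{equation}
where $g=k-|V(G)|+1$ is the cycle rank of $G$. Let $\ell$ be the number of leaves of $G$.

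\begin{lemma}\label{l:count}
Let $(\ell,g)\ne(0,1)$ and $L\ge1$. The sum of $1/k!$ over all connected triples with $k\le L$ arcs, $\ell$ leaves and cycle rank $g$ is at most $(3L)^{20(\ell+g)}$.
\end{lemma}

\begin{proof}
Let $q$ be the number of arc ends at vertices of degree other than two. Since $\sum_v(\deg v-2)=2g-2$, we have $1\le q\le\ell+3(\ell+2g-2)\le6(\ell+g)$.

Cut $G$ at these vertices into $q/2$ paths. At a vertex of degree two, either two unmarked tails meet, or two unmarked heads meet, or a marked head meets a marked tail. So each path is determined by its length, the direction of its first arc, and whether it is marked. This gives at most $4k$ choices per path. There are at most $(2k+1)^{2q}$ choices for the gluing maps at the $q$ ends, and at most $k!$ labellings. So for given $k$ and $q$ there are at most $k!(3k)^{3q}$ triples. Now sum over $k\le L$ and $q\le 2k$.
\end{proof}

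\begin{proof}[Proof of Proposition \ref{p:local}]
Put $L=\lceil C_0\log(1/\Theta)\rceil$ for a large constant $C_0$, and $A=(3L)^{20}$. By \eqref{e:theta}, $L=O(\log n)$. So every fixed power of $A$ is $o(n^{1/6})$, and it is also $o(\Theta^{-1/2})$. For a formal power series $f=\sum_kf_kt^k$, put $\|f\|_L=\sum_{k\le L}|f_k|$. This seminorm is submultiplicative. We sort the terms of \eqref{e:cluster} into five classes.

\smallskip\noindent\textbf{(1) Cycles: $(\ell,g)=(0,1)$.}
An unmarked cycle alternates in direction, so $k=2l$. There are $(2l-1)!$ such triples, each with positive sign and weight $\tr X^l$. There are $(k-1)!$ marked cycles, each with negative sign and weight $\tr B^k$. Since $\tr B^{2l}=(-1)^l\tr X^l$ and odd traces vanish, this class contributes $\sum_{l\text{ odd}}t^{2l}\tr X^l/l$.

\smallskip\noindent\textbf{(2) Paths: $(\ell,g)=(2,0)$.}
These are unmarked and alternating. For odd $k$ the weight is $\pm\one^TB^k\one=0$. For $k=2l+2$ there are two isomorphism types, each with $k!/2$ labellings, negative sign and weight $y^TX^ly$. This class contributes $-\sum_{l\ge0}t^{2l+2}y^TX^ly$.

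\smallskip\noindent\textbf{(3) Other graphs with $\ell\ge2$.}
Averaging over the position of a leaf produces a factor $\pm y_x$, where $x$ is the position of its neighbour. We have $\avg_x|y_x|\le|y|/\sqrt n$, and $\avg_x|y_x|^j\le|y|^j/n$ for $j\ge2$. So $|s(G,T)|\le|y|^\ell/n$, while $s(G,R)=0$. By Lemma \ref{l:count}, the seminorm of this class is at most
\[ \sum_{\ell\ge2,\ \ell+g\ge3}(A|y|)^\ell(A/n)^g\le CA^3|y|^2(|y|+1/n)=o(\Theta). \]

\smallskip\noindent\textbf{(4) Graphs with $\ell\le1$ and $g\ge2$.}
By Lemmas \ref{l:sample} and \ref{l:count}, the contributions for $T$ and $R$ differ by at most $CA^4\delta/n$ in seminorm. This is $o(\Theta)$ by \eqref{e:theta}.

\smallskip\noindent\textbf{(5) A cycle with a pendant path: $(\ell,g)=(1,1)$.}
The weight is $\pm\sum_x(B^j)_{xx}(B^i\one)_x$ for some $i,j\ge1$. It vanishes for $R$, and also when $j$ is odd. For $j=2l$ write $(X^l)_{xx}=r-\varepsilon_x$, where $r=n^{-1}\tr X_R^l\le1/n$. By \eqref{e:diag}, $0\le\varepsilon_x\le1/n$. By Lemma \ref{l:sample} applied to a cycle, $\sum_x\varepsilon_x\le CL^6\delta$. Also $|\one^TB^i\one|\le|y|^2$ and $|B^i\one|\le|y|$. So the weight is at most
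\[ |y|^2/n+|y|\,(CL^6\delta/n)^{1/2}\le CL^3n^{-1/6}\Theta \]
in modulus. By Lemma \ref{l:count}, this class too has seminorm $o(\Theta)$.

\smallskip
We have shown that $\log b_T-\log b_R=\Delta+E$, where $\|E\|_L=o(\Theta)$ and
\[ \Delta(t)=-\sum_{l\text{ odd}}\frac{t^{2l}}l\big(\tr X_R^l-\tr X^l\big)-\sum_{l\ge0}t^{2l+2}\,y^TX^ly. \]
By \eqref{e:diag}, no coefficient of $\Delta$ is positive. Therefore
\[ \|\Delta\|_L\le-\Delta(1)=\Gamma(T)+y^T(I-X)^{-1}y\le2\Theta. \]
Lemma \ref{l:series} gives $\|b_R\|_L\le C$. Exponentiating, we obtain $\|b_T-b_R-b_R\Delta\|_L=o(\Theta)$.

The $k$th coefficient of $\Delta$ is $O(0.7^k)$. Combined with Lemma \ref{l:series}, this shows that the terms of degree above $L$ contribute $o(\Theta)$ to each of $Z(T)$, $Z(R)$ and $b_R(1)\Delta(1)$, if $C_0$ is large. Finally, $\tilde w_k=1+o(1)$ uniformly for $k\le L$, and $\|b_R\Delta\|_L=O(\Theta)$. Hence
\[ Z(T)-Z(R)=b_R(1)\Delta(1)+o(\Theta)\qquad\text{and}\qquad b_R(1)=Z(R)+o(1), \]
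which proves the proposition.
\end{proof}

\section{Completing the proof of the main results}\label{s:final}

\begin{proof}[Proof of Theorem \ref{t:formula}]
Put $q(U)=\per(J+S)[U^c]/(n-|U|)!$. By Lemma \ref{l:gj},
\begin{align*}
Z_p(T)&=\sum_{j=0}^n\frac{(-1)^j}{j!}\avg_{|U|=j}\big(q(U)\det S[U]\big),\\
Z_c(T)&=-\sum_{j=0}^n\frac{(-1)^jj}{j!}\avg_{|U|=j}\big(q(U)\det(J+S)[U]\big).
\end{align*}
The function $\Phi$ is bounded, so \eqref{e:per1} gives $0\le q(U)\le C$ for all $U$. The determinants are at most $(2\sqrt j)^j$ in modulus. So both series are dominated by a fixed convergent series.

Fix $j$, and let $B',y'$ be the data of $T-U$, padded with zeros. Then $\|B'-B\|_F\to0$, and $y'_i=y_i+O(j/n)$ for $i\notin U$. We may assume that $|y|$ either tends to infinity or is bounded. In the first case $|y'|\to\infty$, so $q(U)\to0$ uniformly in $U$. Then $Z_p$, $Z_c$ and $\Lambda\omega$ all tend to zero.

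Suppose that $|y|$ is bounded. The average of $\sum_{i\in U}y_i^2$ is $j|y|^2/n$. So $|y'-y|=o(1)$, and hence $q(U)=\Phi(T)+o(1)$, for all but a vanishing proportion of the sets $U$. By dominated convergence, we may replace $q(U)$ by $\Phi(T)$, and $1/j!$ by $\binom njn^{-j}$. The resulting sums are expansions of determinants in principal minors:
\[ Z_p(T)=\Phi(T)\det(I-B)+o(1),\qquad Z_c(T)=-\Phi(T)\,\chi'(1)+o(1), \]
where $\chi(z)=\det(I-zB-zJ/n)$. Uniformly for $|z|\le3/2$,
\[ \chi(z)=\det(I-zB)\Big(1-\frac zn\one^T(I-zB)^{-1}\one\Big)=(1-z)\det(I-zB)+O(|y|/\sqrt n). \]
So $-\chi'(1)=\det(I-B)+o(1)$. Since $\det(I-B)=\det(I+X)^{1/2}$, the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:max}]
The upper bound follows from Theorem \ref{t:formula}, Proposition \ref{p:var} and $\omega\le1$. For odd $n$ the carousel has $\omega=1$ and $\Lambda\to\kappa$. For even $n$, delete a vertex from $R_{n+1}$. The resulting tournament has $|y|^2=1/n$ and $\Lambda=\Lambda(R_{n+1})+o(1)$, so it also attains $\kappa+o(1)$.
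\end{proof}

\begin{proof}[Proof of Theorem \ref{t:exact}]
Let $Z$ be $Z_p$ or $Z_c$. Suppose that for infinitely many odd $n$ there is a tournament $T\not\cong R$ with $Z(T)\ge Z(R)$. By Theorem \ref{t:formula},
\[ \Lambda(R)-o(1)\le\Lambda(T)\,\omega(T)\le\Lambda(R)\,e^{-\Theta}, \]
so $\Theta\to0$. Proposition \ref{p:local} then gives $Z(T)-Z(R)\le-(\kappa-o(1))\Theta$. By \eqref{e:theta} we have $\Theta>0$, so this is negative for large $n$, a contradiction.
\end{proof}

\begin{thebibliography}{GKLV23}

\bibitem[AAR01]{AAR} I. Adler, N. Alon and S. M. Ross, On the maximum number of Hamiltonian paths in tournaments, \emph{Random Structures Algorithms} 18 (2001), 291--296.

\bibitem[Alo90]{Al} N. Alon, The maximum number of Hamiltonian paths in tournaments, \emph{Combinatorica} 10 (1990), 319--324.

\bibitem[AE26]{AE} N. Anari and F. Ebrahimnejad, Optimal $e^{(\gamma+o(1))n}$-approximation of the permanent of positive semidefinite matrices, arXiv:2605.21946.

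\bibitem[BC00]{BC} L. Babai and P. J. Cameron, Automorphisms and enumeration of switching classes of tournaments, \emph{Electron. J. Combin.} 7 (2000), R38.

\bibitem[Br\'e73]{Br} L. M. Br\'egman, Some properties of nonnegative matrices and their permanents, \emph{Soviet Math. Dokl.} 14 (1973), 945--949.

\bibitem[Cor18]{Co} L. N. Coregliano, Quasi-carousel tournaments, \emph{J. Graph Theory} 88 (2018), 192--210.

\bibitem[Cuc07]{Cu} B. Cuckler, Hamiltonian cycles in regular tournaments, \emph{Combin. Probab. Comput.} 16 (2007), 239--249.

\bibitem[FK05]{FK} E. Friedgut and J. Kahn, On the number of Hamiltonian cycles in a tournament, \emph{Combin. Probab. Comput.} 14 (2005), 769--781.

\bibitem[FM21]{FM} Y. V. Fyodorov and S. Muirhead, The band structure of a model of spatial random permutation, \emph{Probab. Theory Related Fields} 179 (2021), 543--587.

\bibitem[GJ81]{GJ} I. P. Goulden and D. M. Jackson, The enumeration of directed closed Euler trails and directed Hamiltonian circuits by Lagrangian methods, \emph{European J. Combin.} 2 (1981), 131--135.

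\bibitem[GKLV23]{GKLV} A. Grzesik, D. Kr\'al', L. M. Lov\'asz and J. Volec, Cycles of a given length in tournaments, \emph{J. Combin. Theory Ser. B} 158 (2023), 117--145.

\bibitem[Jan97]{Ja} S. Janson, \emph{Gaussian Hilbert Spaces}, Cambridge University Press, 1997.

\bibitem[McC14]{Mc} P. McCullagh, An asymptotic approximation for the permanent of a doubly stochastic matrix, \emph{J. Stat. Comput. Simul.} 84 (2014), 404--414.

\bibitem[OS26]{OS} A. Ottolini and S. Starr, Pal's permanent conjecture: proof for block uniform matrices, arXiv:2605.25274.

\bibitem[Ree62]{Re} I. S. Reed, On a moment theorem for complex Gaussian processes, \emph{IRE Trans. Inform. Theory} 8 (1962), 194--195.

\bibitem[Sze43]{Sz} T. Szele, Kombinatorikai vizsg\'alatok az ir\'any\'itott teljes gr\'affal kapcsolatban, \emph{Mat. Fiz. Lapok} 50 (1943), 223--256.

\bibitem[Wis07]{Wi} G. Wiseman, Enumeration of paths and cycles and $e$-coefficients of incomparability graphs, preprint, 2007.

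\bibitem[Wor]{Wo} N. C. Wormald, Tournaments with many Hamilton cycles, preprint.

\end{thebibliography}

\end{document}
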